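\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[citecolor=blue,linkcolor=black,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Real}{Re}

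\begin{document}

\title[Double exponential lower bounds for advection diffusion]{Double exponential lower bounds for advection diffusion equations with $BV$ velocity field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Drivas, Elgindi, Iyer and Jeong, and Bru\'e and Nguyen, conjectured a diffusive analogue of Bressan's mixing conjecture: the energy of a passive scalar decays at most double exponentially in the $L^1_tL^p_x$ norm of the velocity gradient, uniformly in the diffusivity. We prove such a bound, for all times, for every diffusivity outside an exponentially thin set. For $p>1$ it holds for every bounded $BV$ datum. At the endpoint $p=1$, where Bressan's conjecture is false, it holds for almost every datum and for every $BV$ velocity field. The underlying estimate on the solution operator is sharp. It shows that the least cost of damping all data by a factor $\eps\le\mu$, for all diffusivities in $[\mu,2\mu]$, is of order $\log(1/\mu)+\log\log(1/\eps)$.
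\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and main results}

Let $d\ge2$ and $\TT^d=\R^d/\Z^d$. We call a velocity field $b$ \emph{admissible} if it is divergence free and belongs to $L^1_\loc([0,\infty),BV(\TT^d,\R^d))$. For $\nu\ge0$ we consider
\begin{equation}\label{CE}
\begin{dcases}
\partial_tu^\nu+b\cdot\nabla u^\nu-\nu\Delta u^\nu=0\quad\text{on }(0,\infty)\times\TT^d,\\
u^\nu(0,\cdot)=u_0,
\end{dcases}\tag{$E_\nu$}
\end{equation}
and we measure the cost of stirring by
\[
M_1(t):=\int_0^t|Db_s|(\TT^d)\di s,\qquad M_p(t):=\int_0^t\norm{\nabla b_s}_{L^p}\di s\quad(1<p<\infty).
\]
A bounded datum gives rise to exactly one bounded, weakly continuous, distributional solution. For $\nu=0$ this is the theorem of DiPerna--Lions and Ambrosio \cite{DL,Ambrosio}, which also gives conservation of the $L^2$ norm. The proof extends to $\nu>0$ because the Laplacian commutes with convolutions, see \cite{Figalli}. We write $u^\nu_t=S^\nu_tu_0$. The map $S_t^\nu$ extends to a contraction of $L^2$, and $\norm{S_t^\nu}$ denotes its norm on mean free functions.

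\subsection*{The diffusive version of Bressan's conjecture}
How fast can stirring dissipate a scalar? For Lipschitz fields, the frequency function of Poon \cite{Poon,MD} gives
\begin{equation}\label{eq:Poon}
\norm{u^\nu_t}_{L^2}\ge\norm{u_0}_{L^2}\exp\left\{-\nu\frac{\norm{\nabla u_0}_{L^2}^2}{\norm{u_0}_{L^2}^2}\int_0^te^{2\int_0^s\norm{\nabla b_r}_{L^\infty}\di r}\di s\right\}.
\end{equation}
This argument needs the propagation of $W^{1,2}$ regularity, which is not available for Sobolev fields. The following was proposed for $p=1$ in \cite[Conjecture 1.7]{DEIJ}, as the counterpart with diffusion of Bressan's mixing conjecture \cite{Bressan}. Bru\'e and Nguyen \cite[Conjecture 0.6]{BN} stated it for all $p\in[1,\infty)$, with $\omega(\nu)=\log(1/\nu)^{-p}$.

\begin{conjecture}\label{conj}
There is a function $\omega$, with $\omega(\nu)\to0$ as $\nu\to0$, such that for regular data
\[
\norm{u_t^\nu}_{L^2}\ge\norm{u_0}_{L^2}\exp\left\{-C_1\,\omega(\nu)\int_0^te^{C_2M_p(s)}\di s\right\}\qquad\text{for }t>0,\ \nu\in(0,1).
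\]
Here $C_1=C_1(u_0,p,d)$ and $C_2=C_2(p,d)$.
\end{conjecture}

To our knowledge, no double exponential bound that is uniform in $\nu$ has been obtained for any finite $p$. Bru\'e and Nguyen proved a triple exponential bound when $p>2$ and $b\in L^\infty_t(W^{1,p}_x\cap L^\infty_x)$ \cite[Proposition 3.2]{BN}. For bounded fields there is a double exponential bound with $1/\nu$ in the inner exponent \cite{MD}, and the double exponential decay does occur at fixed $\nu$ \cite{Rowan,KX}. The estimates of Seis \cite{Seis} and Meyer--Seis \cite{MS} cover all $p>1$, but they bound the energy from below only while the cost is $O(\log(1/\nu))$.

For $p=1$ even the inviscid analogue fails. Bou-Rabee and Cooperman \cite{BRC} have recently disproved Bressan's conjecture, by mixing a set to scale $e^{-M\log M}$ at cost $O(M)$. In the opposite direction, Huysmans and Said \cite{HS} bound the mixing scale from below by a tower of exponentials.

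\subsection*{Lower bound on the solution operator}
Our first result says that, nevertheless, an estimate of the form \eqref{eq:Poon} holds for the solution operator of every $BV$ field at most diffusivities. The Lebesgue measure of a set $E\subset\R$ is denoted by $|E|$.

\begin{theorem}\label{thm:operator}
There is $C=C(d)$ with the following property. Let $b$ be admissible, $t>0$ and $K\ge1$. Then
\begin{equation}\label{eq:operator}
\norm{S^\nu_t}\ge\exp\left\{-C(1+M_1(t))-K\,\nu t\,e^{C(1+M_1(t))}\right\}
\end{equation}
for all $\nu>0$ outside a set $E$ such that $|E\cap(0,\mu)|\le e^{-K}\mu$ for every $\mu>0$.
\end{theorem}

The double exponential term is optimal up to the value of $C$.

\begin{theorem}\label{thm:sharp}
For every $t>0$, $\mu>0$ and integer $n\ge1$ there is a smooth admissible field with $M_1(t)\le8dn$ such that
\[
\norm{S^\nu_t}\le2\exp\left\{-2^n\nu t/d\right\}\qquad\text{for every }\nu\in(0,\mu].
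\]
\end{theorem}

\subsection*{The conjecture at generic diffusivity}
We next give bounds that hold for all times at once, with a much smaller exceptional set.

\begin{definition}
A Borel set $E\subset(0,1)$ is \emph{thin} if $|E\cap(0,\mu)|\le\mu\,e^{-1/\sqrt\mu}$ for every $\mu\in(0,1)$.
\end{definition}

Set $\tau(t):=(1+t)\log(2+t)$. Let $(e_k)_{k\in\Z^d}$ be the real Fourier basis of $L^2(\TT^d)$. That is, $e_0=1$, and $e_k=\sqrt2\cos(2\pi k\cdot x)$, $e_{-k}=\sqrt2\sin(2\pi k\cdot x)$ when the first nonzero entry of $k$ is positive. Given a nonzero mean free $v\in W^{1,2}\cap L^\infty$, we consider the random datum
\begin{equation}\label{eq:random}
u_0:=v+\delta\sum_{k\ne0}\xi_k\,e^{-|k|}e_k ,
\end{equation}
where the $\xi_k$ are independent and uniform on $[-1,1]$. The number $\delta>0$ is arbitrary, subject to $\delta^2\sum_ke^{-2|k|}\le\norm v_{L^2}^2/4$. Thus $u_0$ is an arbitrarily small real analytic perturbation of $v$.

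\begin{theorem}\label{thm:generic}
There are a constant $C_2$ and a function $\omega$ with $\omega(\nu)\to0$ as $\nu\to0$, both depending only on $d$, with the following property. For every admissible $b$ there is a thin set $E$, depending only on $b$, such that for every $\nu\in(0,1)\setminus E$ and $\lambda\ge1$ the datum \eqref{eq:random} satisfies
\begin{equation}\label{eq:generic}
\norm{u_t^\nu}_{L^2}\ge\norm{u_0}_{L^2}\exp\left\{-C_1\lambda\,\omega(\nu)\,\tau(t)\,e^{C_2M_1(t)}\right\}\qquad\text{for all }t\ge0
\end{equation}
with probability at least $1-e^{-\lambda}$. Here $C_1=C_1(v,\delta,d)$.

If $b\in L^1_\loc([0,\infty),W^{1,p})$ with $1<p<\infty$, the same holds with $\log(1/\nu)^{-p}$ and $M_p$ in place of $\omega(\nu)$ and $M_1$, and with $C_1$ depending also on $p$.
\end{theorem}

When $p>1$ no randomization is needed, if the constant in the inner exponent is allowed to depend on the datum.

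\begin{theorem}\label{thm:sobolev}
Let $1<p<\infty$, let $b\in L^1_\loc([0,\infty),W^{1,p})$ be divergence free, and let $u_0\in BV\cap L^\infty$ be nonzero. There is a thin set $E$ such that
\begin{equation}\label{eq:sobolev}
\norm{u_t^\nu}_{L^2}\ge\norm{u_0}_{L^2}\exp\left\{-C\log(1/\nu)^{-p}\,\tau(t)\,e^{CM_p(t)}\right\}
\end{equation}
for all $\nu\in(0,1)\setminus E$ and all $t\ge0$. The constant $C=C(u_0,p,d)$ does not depend on $b$.
\end{theorem}

Theorem \ref{thm:sobolev} is false for $p=1$. In fact the construction of \cite{BRC} gives a datum that decays faster than any double exponential of the cost, for all $\nu\in(0,1)$ simultaneously (Proposition \ref{prop:counter}).

We stress what is not proved. The results above differ from Conjecture \ref{conj}, read literally, in three ways.
\begin{enumerate}
\item A thin set of diffusivities is excluded. We do not decide here whether this is necessary.
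\item A datum independent $C_2$, and the endpoint $p=1$, are obtained for almost every datum rather than for every datum. For $p=1$ the function $\omega$ is not explicit.
\item The time integral is replaced by $\tau(t)e^{C_2M_p(t)}$. For the fields $b\in L^\infty_tW^{1,p}_x$ studied in \cite{BN}, both quantities are at most $e^{C(1+t)}$.
\end{enumerate}
Passing from $b$ to $\alpha b(\alpha t,x)$ has the same effect as passing from $\nu$ to $\nu/\alpha$. So one may also read our theorems at a fixed diffusivity, as statements about an arbitrary stirring protocol run at a generic speed.

\subsubsection*{Idea of the proof of the lower bounds}
Estimates for rough flows have additive errors. They say nothing once the solution is smaller than these errors, and this is why the known bounds stop at cost $O(\log(1/\nu))$. We do not follow the solution beyond that point. Instead we fix $b$ and $t$, and move the diffusivity. By incompressibility, the matrix elements of $S^\nu_t$ extend to bounded holomorphic functions on the half plane $\{\Real\nu>0\}$. If such a function is not small at one point $\sigma>0$, then it is at least $e^{-O(\nu/\sigma)}$ at most points $\nu\ge\sigma$. It is therefore enough to have a lower bound at one diffusivity $\sigma$ with $\sigma t=e^{-C(1+M_p(t))}$, and the ratio $\nu/\sigma$ produces the double exponential. The function theoretic lemma is a variant of Cartan's estimate \cite{Levin}. The use of subharmonicity in a parameter to bound products of operators from below goes back to Herman \cite{Herman}.

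For $p>1$ the bound at $\sigma$ is a routine variant of the Lagrangian estimates of Crippa--De Lellis \cite{CDL} and Bonicatto--Ciampa--Crippa \cite{BCC}. For $p=1$ we show that some low Fourier mode survives, without knowing which one. This follows from a bound on the entropy of the smoothed fundamental solution, which involves a single length scale and hence no maximal function. It is in the spirit of Ruelle's inequality \cite{Ruelle}, which was extended to Sobolev flows with $p>1$ in \cite{BCJ}.

\subsubsection*{Idea of the proof of Theorem \ref{thm:sharp}}
Hyperbolic toral automorphisms alternated with the heat semigroup give double exponential decay \cite{FW,FI}. They are not isotopic to the identity, but they are generated by discontinuous shears of finite $BV$ cost, and these can be smoothed and run arbitrarily fast.

\subsubsection*{Applications}
Bressan asked for the least cost of mixing. The corresponding problem with diffusion, for a protocol that has to work for all data and over a range of diffusivities, has the following answer. Let
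\[
\mathcal C(\mu,\eps):=\inf\left\{M_1(1):\ b\text{ admissible},\ \norm{S_1^\nu}\le\eps\text{ for all }\nu\in[\mu,2\mu]\right\}.
\]

\begin{corollary}\label{cor:cost}
There are $c,C,\mu_0>0$, depending only on $d$, such that for $0<\eps\le\mu\le\mu_0$
\[
c\left(\log\frac1\mu+\log\log\frac1\eps\right)\le\mathcal C(\mu,\eps)\le C\left(\log\frac1\mu+\log\log\frac1\eps\right).
\]
\end{corollary}

A second application is a form of backward uniqueness that holds for every $BV$ field and every datum.

\begin{proposition}\label{prop:extinction}
Let $b$ be admissible, let $u_0\in L^2$ be nonzero and let $t>0$. The diffusivities $\nu>0$ for which $u_t^\nu=0$ form a finite or countable set $\{\nu_j\}$ with $\sum_j1/\nu_j<\infty$.
\end{proposition}

\subsection*{Organization of the paper}
Section \ref{sec:holomorphic} studies the dependence on the diffusivity and proves Proposition \ref{prop:extinction}. Section \ref{sec:small} contains the estimates at small diffusivity. The two are combined in Section \ref{sec:proofs} to prove Theorems \ref{thm:operator}, \ref{thm:sobolev} and \ref{thm:generic}. Section \ref{sec:examples} contains the examples and the proof of Corollary \ref{cor:cost}.

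\section{Holomorphic dependence on the diffusivity}\label{sec:holomorphic}

We first record two consequences of uniqueness. The function $t\mapsto\norm{S^\nu_tf}_{L^2}$ is nonincreasing, since the evolution from any time $s$ to a later time is a contraction. Next, let $b^n$ be space-time mollifications of $b$, extended by zero to negative times. Their costs satisfy $\limsup_nM_p^n(t)\le M_p(t)$, and their solution operators satisfy
\begin{equation}\label{eq:approx}
S_t^{\nu,n}f\rightharpoonup S_t^\nu f\quad\text{weakly in }L^2,\qquad\text{for all }\nu\ge0,\ t\ge0,\ f\in L^2.
\end{equation}
Indeed, for bounded $f$ every weak limit is a bounded solution of \eqref{CE}, and the general case follows by density. For $\nu=0$ the convergence is strong, because the norm is conserved. In the same way, $S^\nu_tf\rightharpoonup S_t^0f$ as $\nu\downarrow0$.

Let $\HH:=\{z\in\mathbb C:\Real z>0\}$, and let $\ip\cdot\cdot$ be the scalar product of $L^2$.

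\begin{lemma}\label{lem:holomorphic}
Let $b$ be admissible, $t\ge0$ and $f,g\in L^2$. The function $\nu\mapsto\ip{S^\nu_tf}{g}$, $\nu>0$, extends to a holomorphic function on $\HH$ whose modulus is at most $\norm f_{L^2}\norm g_{L^2}$.
\end{lemma}

\begin{proof}
Suppose first that $b$ is smooth. Let $\Pi_N$ be the projection on frequencies $|k|\le N$, and solve
\[
\partial_sw=\Pi_N(z\Delta w-b\cdot\nabla w),\qquad w_0=\Pi_Nf,
\]
for a complex valued $w$. This is a linear system of ordinary differential equations, so $\ip{w_t}g$ is an entire function of $z$. Since $b$ is real and divergence free,
\[
\frac{\di}{\di s}\norm{w_s}_{L^2}^2=-2\Real z\,\norm{\nabla w_s}_{L^2}^2\le0\qquad\text{for }z\in\HH.
\]
For $z=\nu>0$, these Galerkin approximations converge weakly to $S^\nu_tf$. By Vitali's theorem the functions $\ip{w_t}g$ converge locally uniformly on $\HH$, and the limit is the desired extension. For general $b$, use \eqref{eq:approx} and Vitali's theorem once more.
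\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extinction}]
Take $f=u_0$ and $g=S^0_tu_0$ in Lemma \ref{lem:holomorphic}. The resulting function tends to $\norm{u_0}_{L^2}^2>0$ as $\nu\downarrow0$. Hence it is not identically zero, and its positive zeros $\nu_j$ stay away from the origin. They satisfy the Blaschke condition $\sum_j\nu_j/(1+\nu_j^2)<\infty$, which gives the claim.
\end{proof}

\subsection{Propagation of a lower bound along the real axis}

\begin{lemma}\label{lem:Cartan}
Let $F$ be holomorphic on $\HH$ with $|F|\le1$, and suppose that $|F(\sigma)|\ge e^{-A}$ for some $\sigma>0$ and $A>0$. Then for every $\mu\ge\sigma$ and $K\ge1$,
\[
\left|\left\{\nu\in[\mu,2\mu]:\ -\log|F(\nu)|>60\,KA\,\mu/\sigma\right\}\right|\le e^{-K}\mu .
\]
\end{lemma}

\begin{proof}
Let $a_j$ be the zeros of $F$, counted with multiplicity. Dividing $F$ by its Blaschke product \cite[Chapter II]{Garnett}, we find a nonnegative harmonic function $h$ on $\HH$ such that, for $\nu>0$,
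\[
-\log|F(\nu)|=h(\nu)+\sum_jG(\nu,a_j),\qquad G(\nu,a):=\log\frac{|\nu+a|}{|\nu-a|}.
\]
Set $w(\nu,a):=4\nu\Real a/|\nu+a|^2$. Then $G=-\frac12\log(1-w)$. Thus $w\le2G$ always, and $G\le w$ whenever $w\le1/2$. The function $w(\nu,a)/\nu$ is nonincreasing in $\nu$, and so is $h(\nu)/\nu$ by Harnack's inequality. Therefore
\begin{equation}\label{eq:Harnack}
h(\nu)+\sum_jw(\nu,a_j)\le\frac\nu\sigma\Big(h(\sigma)+2\sum_jG(\sigma,a_j)\Big)\le\frac{2A\nu}\sigma\qquad\text{for }\nu\ge\sigma.
\end{equation}

Put $B:=A\mu/\sigma$, and call a zero \emph{close} if $w(\mu,a_j)\ge1/4$. By \eqref{eq:Harnack} at $\nu=\mu$, the number $n$ of close zeros is at most $8B$. A close zero satisfies $|a_j|^2\le|\mu+a_j|^2\le16\mu|a_j|$, so $|\nu+a_j|\le18\mu$ for $\nu\in[\mu,2\mu]$. Every other zero satisfies $w(\nu,a_j)\le2w(\mu,a_j)\le1/2$ on this interval, so that $G\le w$ for it. Using \eqref{eq:Harnack} again,
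\[
-\log|F(\nu)|\le4B+\sum_{a_j\text{ close}}\log\frac{18\mu}{|\nu-a_j|}\qquad\text{for }\nu\in[\mu,2\mu].
\]
If $n=0$ we are done. Otherwise write the last sum as $n\varphi(\nu)$. By convexity of the exponential,
\[
\int_\mu^{2\mu}e^{\varphi(\nu)/2}\di\nu\le\frac1n\sum_{a_j\text{ close}}\int_\mu^{2\mu}\left(\frac{18\mu}{|\nu-a_j|}\right)^{1/2}\di\nu\le\sqrt{18\mu}\int_{-\mu/2}^{\mu/2}\frac{\di y}{\sqrt{|y|}}=12\mu .
\]
Hence $\varphi\le7K$ outside a set of measure at most $12e^{-7K/2}\mu\le e^{-K}\mu$. Outside that set we have $-\log|F|\le4B+56KB\le60KB$.
\end{proof}

\subsection{A single exceptional set for all times}
Given an admissible $b$ and a compact subset $\mathcal K$ of the unit ball of $L^2$, set
\[
\Gamma(\nu,t):=-\log\max_{f\in\mathcal K}\norm{S^\nu_tf}_{L^2}.
\]
This quantity is nondecreasing in $t$.

\begin{proposition}\label{prop:alltimes}
Let $m:[0,\infty)\to[1,\infty)$ be continuous and nondecreasing. Assume that
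\begin{equation}\label{eq:hyp}
\Gamma(\nu,t)\le m(t)\qquad\text{whenever }0<\nu\,t\,m(t)\le1 .
\end{equation}
Then there is a thin set $E$ such that, with an absolute constant $C$,
\[
\Gamma(\nu,t)\le C\sqrt\nu\;t\log(2+t)\,m(t)^3\qquad\text{whenever }\nu\in(0,1)\setminus E\text{ and }\nu\,t\,m(t)>1 .
\]
\end{proposition}

\begin{proof}
The function $a(t):=t\,m(t)$ is continuous and strictly increasing from $0$ to $\infty$. Define $t_n$ by $a(t_n)=2^n$. By \eqref{eq:hyp} and Lemma \ref{lem:holomorphic}, there are $f_n\in\mathcal K$ and a unit vector $g_n$ such that $F_n(\nu):=\ip{S^\nu_{t_n}f_n}{g_n}$ satisfies the assumptions of Lemma \ref{lem:Cartan} with $\sigma=2^{-n}$ and $A=m(t_n)$. Note that $\Gamma(\nu,t_n)\le-\log|F_n(\nu)|$ for every $\nu>0$.

For $n\ge j\ge1$, apply that lemma with $\mu=2^{-j}$ and $K=2^{j/2}+2n\le3n2^{j/2}$. We get a Borel set $E_{j,n}\subset I_j:=[2^{-j},2^{1-j}]$ such that
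\[
|E_{j,n}|\le2^{-j}e^{-2^{j/2}}e^{-2n},\qquad\Gamma(\nu,t_n)\le180\,n\,2^n\,m(t_n)\sqrt\nu\quad\text{for }\nu\in I_j\setminus E_{j,n}.
\]
Let $E$ be the union of the sets $E_{j,n}\cap(0,1)$. Only the indices with $2^{-j}<\mu$ contribute to $E\cap(0,\mu)$. Since $\sum_{n\ge1}e^{-2n}<1/2$, the set $E$ is thin.

Now let $\nu\in I_j\setminus E$, $\nu<1$, and suppose $\nu a(t)>1$. Choose $n$ with $2^{n-1}<a(t)\le2^n$. Then $2^n>1/\nu\ge2^{j-1}$, so $n\ge j$. Moreover $t\le t_n$ and $m(t_n)=2^n/t_n\le2m(t)$. It follows that
\[
\Gamma(\nu,t)\le\Gamma(\nu,t_n)\le720\,n\sqrt\nu\;t\,m(t)^2 .
\]
Finally, $n\le1+\log_2a(t)\le C\log(2+t)\,m(t)$.
\end{proof}

\section{Estimates at small diffusivity}\label{sec:small}

\subsection{Entropy estimate for \texorpdfstring{$BV$}{BV} fields}
The aim of this subsection is the following statement.

\begin{proposition}\label{prop:mode}
There is $C_*=C_*(d)\ge1$ with the following property. Let $b$ be admissible, $t>0$, and $A:=C_*(1+M_1(t))$. If $0\le\nu t\le e^{-A}$, then there are $k,l\in\Z^d\setminus\{0\}$ such that
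\[
|k|\le e^A,\qquad|l|\le e^A,\qquad|\ip{S_t^\nu e_k}{e_l}|\ge e^{-A}.
\]
\end{proposition}

Let $\rho$ be the probability density on $\R^d$ proportional to $e^{-|x|}$, and let $\rho_r(x):=r^{-d}\rho(x/r)$. Functions on $\TT^d$ are regarded as periodic functions on $\R^d$. We shall use that
\begin{equation}\label{eq:kernel}
|\nabla\rho_r|\le\frac{\rho_r}r,\qquad\int_{\R^d}|h|\rho_r(h)\di h=dr,\qquad\rho_r*e_k=c_ke_k,
\end{equation}
where $c_k:=(1+4\pi^2r^2|k|^2)^{-(d+1)/2}$.

\begin{lemma}\label{lem:entropy}
There is $C=C(d)$ such that, for every admissible $b$, $r\in(0,1]$, $\nu\ge0$ and $t\ge0$,
\begin{equation}\label{eq:HS}
\sum_{k,l\in\Z^d}c_k^2c_l^2\ip{S_t^\nu e_k}{e_l}^2\ge r^{-d}\exp\left\{-C-d\,M_1(t)-\frac{\nu t}{r^2}\right\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\sum_kc_k^2<\infty$, by \eqref{eq:approx} and dominated convergence we may assume that $b$ is smooth. Let $\bar\rho_r:=\sum_{j\in\Z^d}\rho_r(\cdot+j)$, and for $x\in\TT^d$ set
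\[
P_s(x,\cdot):=S_s^\nu\big[\bar\rho_r(\cdot-x)\big],\qquad Q_s(x,\cdot):=\rho_r*P_s(x,\cdot).
\]
By the maximum principle, $P$ and $Q$ are bounded and bounded away from zero. Conservation of mass gives $\int P_s(x,y)\di y=1$. By linearity, and since constants are solutions, we also have $\int P_s(x,y)\di x=1$. Derivatives below act on the second variable. The first property in \eqref{eq:kernel} and the positivity of $P$ give the pointwise bound
\begin{equation}\label{eq:logLip}
|\nabla\log Q_s|\le1/r .
\end{equation}

We have $\partial_sQ=-\operatorname{div}\big(\rho_r*(bP)\big)+\nu\Delta Q$. Also $\int\nabla\log Q\cdot b\,Q\di z=\int b\cdot\nabla Q\di z=0$. Therefore
\begin{align*}
\frac{\di}{\di s}\iint Q_s\log Q_s
={}&\iint\!\int_{\R^d}\nabla\log Q_s(x,z)\cdot\big(b_s(z-h)-b_s(z)\big)\rho_r(h)P_s(x,z-h)\di h\di z\di x\\
&-\nu\iint|\nabla\log Q_s|^2Q_s .
\end{align*}
Use \eqref{eq:logLip} in both terms, and in the first one integrate in $x$ first. This gives
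\[
\frac{\di}{\di s}\iint Q_s\log Q_s\ge-\frac1r\int_{\R^d}\rho_r(h)\norm{b_s(\cdot-h)-b_s}_{L^1}\di h-\frac\nu{r^2}\ge-d\norm{\nabla b_s}_{L^1}-\frac\nu{r^2}.
\]
At time zero $Q_0(x,z)=q(z-x)$, where $q$ is the periodization of $\eta_r:=\rho_r*\rho_r$. Since $q\ge\eta_r$,
\[
\iint Q_0\log Q_0=\int_{\R^d}\eta_r\log q\ge\int_{\R^d}\eta_r\log\eta_r\ge d\log(1/r)-C .
\]
As $Q_t$ is a probability density on $\TT^d\times\TT^d$, Jensen's inequality gives $\iint Q_t^2\ge\exp\iint Q_t\log Q_t$. So $\iint Q_t^2$ is at least the right hand side of \eqref{eq:HS}. Finally, $Q_t$ is the integral kernel of $f\mapsto\rho_r*S_t^\nu(\rho_r*f)$. Hence $\iint Q_t^2$ is the squared Hilbert--Schmidt norm of this operator, which is the left hand side of \eqref{eq:HS}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mode}]
Write $s_{kl}:=\ip{S_t^\nu e_k}{e_l}$. Take $r:=e^{-C'(1+M_1(t))}$, with $C'=C'(d)$ so large that the right hand side of \eqref{eq:HS} is at least $3$ whenever $\nu t\le r^2$. The operator $S_t^\nu$ preserves constants and the mean, so the terms with $k=0$ or $l=0$ add up to $1$. Therefore
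\[
\sum_{k,l\ne0}c_k^2c_l^2s_{kl}^2\ge2 .
\]
Since $S_t^\nu$ is a contraction, $\sum_ls_{kl}^2\le1$ and $\sum_ks_{kl}^2\le1$. So for $L\ge1$ the terms with $|k|>L$ or $|l|>L$ contribute at most
\[
2\sum_{|k|>L}c_k^2\le C\,r^{-2d-2}L^{-d-2}.
\]
This is at most $1$ for $L:=C''r^{-2}$, with a suitable $C''=C''(d)$. At most $(3L)^{2d}$ terms remain, and hence one of them has $|s_{kl}|\ge(3L)^{-d}$. It suffices to choose $C_*$ so large that $e^A\ge(3L)^d\ge r^{-2}$.
\end{proof}

\subsection{Uniform absence of anomalous dissipation}
For $N\ge0$ and $\nu>0$, let $D_N(\nu)$ be the supremum of $\norm{u_0}_{L^2}^2-\|S_t^{\nu'}u_0\|_{L^2}^2$ over all $\nu'\in(0,\nu]$, all $t\le N$, all admissible $b$ with $M_1(t)\le N$, and all $u_0$ with $\norm{u_0}_{W^{1,2}}+\norm{u_0}_{L^\infty}\le1$. The next lemma is a standard consequence of \cite{Ambrosio}.

\begin{lemma}\label{lem:compact}
For every $N$ we have $D_N(\nu)\to0$ as $\nu\to0$.
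\end{lemma}

\begin{proof}
Suppose not. Then $N>0$, and there are $\nu_n\to0$, fields $b^n$ and data $u_0^n$ as above that lose a fixed positive amount of energy. We may assume that $u^n_0\to u_0$ in $L^2$. Switching the fields off after the given times, we may assume that $t=N$. Passing to a moving frame, we may assume that $b^n_s$ has zero mean.

We now use $\theta:=(s+M^n_1(s))/(N+M_1^n(N))\in[0,1]$ as the time variable. The solutions $u^n$ then satisfy $|u^n|\le1$ and solve an advection diffusion equation with diffusivity at most $2N\nu_n$. Its velocity field, still denoted by $b^n$, has zero mean and satisfies $|Db^n_\theta|(\TT^d)\le2N$. Along a subsequence, $b^n$ converges weakly-$*$ in $L^\infty_\theta L^{d/(d-1)}_x$ to a divergence free field $b\in L^\infty_\theta BV_x$. For smooth $\psi$ the functions $\theta\mapsto\int u^n_\theta\psi$ are equi-Lipschitz. So we may also assume that $u^n_\theta\rightharpoonup u_\theta$, uniformly in $\theta$.

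Let $\phi_\eta$ be an even spatial mollifier at scale $\eta$. For a smooth test function $\psi$, replacing $b^n$ by $\phi_\eta*b^n$ in $\iint u^nb^n\cdot\nabla\psi$ causes an error $O(\eta)$, uniformly in $n$. The new integral equals $\iint b^n\cdot\phi_\eta*(u^n\nabla\psi)$, and it converges because $\phi_\eta*(u^n\nabla\psi)$ converges uniformly. Hence $u$ is a bounded solution of the transport equation with field $b$ and datum $u_0$. By \cite{Ambrosio} and lower semicontinuity,
\[
\norm{u_0}_{L^2}=\norm{u_1}_{L^2}\le\liminf_n\norm{u_1^n}_{L^2},
\]
which is a contradiction.
\end{proof}

\subsection{Lagrangian estimate for Sobolev fields}

\begin{proposition}\label{prop:lagrangian}
Let $p$, $b$ and $u_0$ be as in Theorem \ref{thm:sobolev}. If $0<\nu t<1$, then
\[
\norm{u_t^\nu}_{L^2}\ge\left(1-C_0\frac{(1+M_p(t))^p}{\log(1/(\nu t))^p}\right)\norm{u_0}_{L^2}.
\]
Here $C_0\ge1$ depends only on $p$, $d$ and an upper bound for $(\norm{u_0}_{L^\infty}+|Du_0|(\TT^d))/\norm{u_0}_{L^2}$.
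\end{proposition}

\begin{proof}
Normalize $\norm{u_0}_{L^\infty}+|Du_0|(\TT^d)=1$ and put $\eps:=\nu t$. Since $\norm{u_t^0}_{L^2}=\norm{u_0}_{L^2}$, it is enough to show that
\begin{equation}\label{eq:pairing}
\norm{u_0}_{L^2}^2-\ip{u_t^\nu}{u_t^0}\le C(p,d)\,\frac{(1+M_p(t))^p}{\log(1/\eps)^p}.
\end{equation}
By \eqref{eq:approx}, and the strong convergence at $\nu=0$, we may assume that $b$ is smooth. Let $W$ be a Brownian motion in $\R^d$, and let $X^\nu$ solve
\[
X^\nu_s(x)=x-\int_0^sb_{t-s'}(X^\nu_{s'}(x))\di s'+\sqrt{2\nu}\,W_s .
\]
For each realization of $W$, the map $X_s^\nu$ preserves the Lebesgue measure on $\TT^d$. Moreover $u_t^\nu=\mathbb E[u_0\circ X_t^\nu]$ and $u_t^0=u_0\circ X_t^0$. So the left hand side of \eqref{eq:pairing} equals $\frac12\mathbb E\norm{u_0\circ X^\nu_t-u_0\circ X^0_t}_{L^2}^2$.

Let $g_s$ be a suitable dimensional multiple of the maximal function of $|\nabla b_s|$. Then (see \cite{CDL})
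\[
|b_s(x)-b_s(y)|\le|x-y|(g_s(x)+g_s(y)),\qquad\norm{g_s}_{L^p}\le C\norm{\nabla b_s}_{L^p}.
\]
Gronwall's lemma yields
\[
|X^\nu_t-X_t^0|\le\sqrt{2\nu}\,\sup_{s\le t}|W_s|\;e^{G},\qquad G:=\int_0^t\big(g_{t-s}(X_s^\nu)+g_{t-s}(X_s^0)\big)\di s .
\]
For every realization, $\norm G_{L^p}\le CM_p(t)$ by measure preservation.

Let $f$ be a mollification of $u_0$ at scale $\eta$, so that $\norm{u_0-f}_{L^2}^2\le C\eta$, $|f|\le1$ and $|\nabla f|\le C/\eta$. Replace $u_0$ by $f$, and split $\TT^d$ into $\{G\le R\}$ and $\{G>R\}$. Using $\mathbb E\sup_{s\le t}|W_s|^2\le Ct$ on the first set and Chebyshev's inequality on the second, we obtain
\[
\mathbb E\norm{u_0\circ X^\nu_t-u_0\circ X^0_t}_{L^2}^2\le C\left(\eta+\frac{\eps\,e^{2R}}{\eta^2}+\frac{M_p(t)^p}{R^p}\right).
\]
Take $\eta=\eps^{1/4}$ and $R=\frac18\log(1/\eps)$. Since $\eps^{1/4}\le C\log(1/\eps)^{-p}$, this proves \eqref{eq:pairing}.
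\end{proof}

\section{Double exponential lower bounds}\label{sec:proofs}

For a nonzero datum we write $\Lambda(\nu,t):=\log(\norm{u_0}_{L^2}/\norm{u_t^\nu}_{L^2})$. We shall use repeatedly that $\sqrt\nu\le C(p)\log(1/\nu)^{-p}$ for $\nu\in(0,1)$.

\subsection{Proof of Theorem \ref{thm:operator}: the solution operator}
Let $A:=C_*(1+M_1(t))$ and $\sigma:=e^{-A}/(2t)$. By Proposition \ref{prop:mode}, we have $\norm{S_t^\nu}\ge e^{-A}$ for every $\nu\le2\sigma$. The same proposition gives $k,l\ne0$ such that $F(\nu):=\ip{S_t^\nu e_k}{e_l}$ satisfies $|F(\sigma)|\ge e^{-A}$. By Lemma \ref{lem:holomorphic}, we may apply Lemma \ref{lem:Cartan} to $F$.

Fix $\mu>0$, and cover $(0,\mu)$ by the intervals $[\mu_j,2\mu_j]$, where $\mu_j:=2^{-j}\mu$ and $j\ge1$. If $\mu_j<\sigma$, the interval lies in $(0,2\sigma]$. If $\mu_j\ge\sigma$, then outside a subset of measure $e^{-K}\mu_j$ we have
\[
-\log\norm{S_t^\nu}\le-\log|F(\nu)|\le60KA\,\frac{\mu_j}\sigma\le120\,K\nu t\,Ae^A .
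\]
Since $\sum_j\mu_j=\mu$, the set where \eqref{eq:operator} fails has measure at most $e^{-K}\mu$ in $(0,\mu)$, provided $C$ is large enough. \qed

\subsection{Proof of Theorem \ref{thm:sobolev}: every datum when \texorpdfstring{$p>1$}{p>1}}
Take $\mathcal K=\{u_0/\norm{u_0}_{L^2}\}$, so that $\Gamma=\Lambda$, and let
\[
m(t):=\exp\left\{(2C_0)^{1/p}(1+M_p(t))\right\}.
\]
Suppose that $0<\nu t\,m(t)\le1$. Then $y:=C_0(1+M_p(t))^p\log(1/(\nu t))^{-p}\le1/2$, and Proposition \ref{prop:lagrangian} gives
\begin{equation}\label{eq:short}
\Lambda(\nu,t)\le-\log(1-y)\le2y\le1 .
\end{equation}
Thus \eqref{eq:hyp} holds. Proposition \ref{prop:alltimes} provides a thin set $E$ and proves \eqref{eq:sobolev} when $\nu\notin E$ and $\nu t\,m(t)>1$.

It remains to consider $0<\nu t\,m(t)\le1$. If $t\le\nu^{-1/2}$, then $\log(1/(\nu t))\ge\frac12\log(1/\nu)$, and \eqref{eq:short} gives $\Lambda(\nu,t)\le2^{p+1}C_0(1+M_p(t))^p\log(1/\nu)^{-p}$. If $t>\nu^{-1/2}$, then \eqref{eq:short} gives $\Lambda(\nu,t)\le1\le\sqrt\nu\,t$. Both bounds imply \eqref{eq:sobolev}. \qed

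\subsection{Proof of Theorem \ref{thm:generic}: almost every datum}
In this proof $C$ depends only on $d$, while $C_v$ may also depend on $v$ and $\delta$. For every realization of \eqref{eq:random} we have $\norm{u_0}_{L^2}\ge\norm v_{L^2}/2$ and $\norm{u_0}_{W^{1,2}}+\norm{u_0}_{L^\infty}\le C_v$.

\medskip\noindent\emph{Step 1: the exceptional set.}
Let $f_k:=e^{-|k|}e_k$ and $\mathcal K:=\{f_k:k\ne0\}\cup\{0\}$, which is compact. Let $m(t):=e^{(C_*+1)(1+M_1(t))}$. If $0<\nu t\,m(t)\le1$, then Proposition \ref{prop:mode} gives, with $A$ as in its statement,
\[
\Gamma(\nu,t)\le e^A+A\le m(t).
\]
By Proposition \ref{prop:alltimes} there is a thin set $E$, depending only on $b$, such that for $\nu\in(0,1)\setminus E$
\begin{equation}\label{eq:B}
\Gamma(\nu,t)\le B(t):=C\,m(t)^3\left(1+\sqrt\nu\;t\log(2+t)\right)\qquad\text{for all }t>0 ,
\end{equation}
where $C\ge1$. From now on we fix such a $\nu$.

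\medskip\noindent\emph{Step 2: the random datum.}
The function $B$ is continuous and strictly increasing to infinity. For $n\ge0$ define $s_n$ by $B(s_n)=2^nB(0)\ge2^n$. Fix $n\ge1$. By \eqref{eq:B} there is a deterministic $k\ne0$ such that $g:=S^\nu_{s_n}f_k$ has norm at least $e^{-B(s_n)}$. We can write $u^\nu_{s_n}=w+\delta\xi_kg$, with $w$ independent of $\xi_k$. For given $w$ and $\eta>0$, the numbers $\xi$ such that $\norm{w+\delta\xi g}_{L^2}\le\delta\eta\norm g_{L^2}$ lie in an interval of length at most $2\eta$. Taking $\eta=e^{-\lambda B(s_n)}$ and using $\lambda\ge1$, we get
\[
\mathbb P\left(\norm{u_{s_n}^\nu}_{L^2}\le\delta e^{-2\lambda B(s_n)}\right)\le e^{-\lambda2^n}.
\]
The sum of these probabilities over $n\ge1$ is at most $e^{-\lambda}$. Suppose that none of these events occurs. For $t\in[s_{n-1},s_n]$ we then have
\[
\norm{u_t^\nu}_{L^2}\ge\norm{u^\nu_{s_n}}_{L^2}\ge\delta e^{-2\lambda B(s_n)}\ge\delta e^{-4\lambda B(t)}.
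\]
So $\Lambda(\nu,t)\le C_v\lambda B(t)$ for all $t\ge0$. With $C_2:=3C_*+4$, this implies
\begin{equation}\label{eq:general}
\Lambda(\nu,t)\le C_v\lambda\left(\frac1{(1+t)e^{M}}+\sqrt\nu\right)\tau(t)\,e^{C_2M}\qquad\text{for all }t\ge0\text{ and }M\ge M_1(t).
\end{equation}

\medskip\noindent\emph{Step 3: the small prefactor.}
Define
\[
\omega(\nu):=\sqrt\nu+\inf_{N\ge0}\left(D_N(\nu)+\frac1{1+N}\right).
\]
This function depends only on $d$, and it tends to zero by Lemma \ref{lem:compact}. Choose $N$ such that $D_N(\nu)+1/(1+N)\le\omega(\nu)$.

If $t>N$ or $M_1(t)>N$, then $(1+t)e^{M_1(t)}\ge1+N\ge1/\omega(\nu)$, and \eqref{eq:generic} follows from \eqref{eq:general}. Otherwise the definition of $D_N$ gives
\[
\norm{u_t^\nu}_{L^2}^2\ge(1-C_v\,\omega(\nu))\norm{u_0}_{L^2}^2 .
\]
If $C_v\,\omega(\nu)\le1/2$, this yields $\Lambda(\nu,t)\le C_v\,\omega(\nu)$. If $C_v\,\omega(\nu)>1/2$, then \eqref{eq:general} is already of the required form. This proves \eqref{eq:generic}.

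\medskip\noindent\emph{Step 4: the case $p>1$.}
Proposition \ref{prop:lagrangian} applies to all realizations of $u_0$ with the same $C_0$. Suppose that $0<t\le\nu^{-1/2}$ and $2^{p+1}C_0(1+M_p(t))^p\le\log(1/\nu)^p$. Then, as in \eqref{eq:short},
\[
\Lambda(\nu,t)\le2^{p+1}C_0(1+M_p(t))^p\log(1/\nu)^{-p},
\]
and $(1+M_p(t))^p\le C(p)e^{M_p(t)}$. If one of the two conditions fails, then $(1+t)e^{M_p(t)}\ge c\log(1/\nu)^p$ with $c=c(p,C_0)>0$. In this case we conclude by \eqref{eq:general} with $M=M_p(t)\ge M_1(t)$. \qed

\section{Sharpness and the cost of dissipation}\label{sec:examples}

Both examples use the following observation. Let $\beta$ be a smooth divergence free field, compactly supported in time in $(0,1)$. The field $\theta^{-1}\beta(s/\theta,x)$ has the same cost as $\beta$. Its solution operator at time $\theta$ and diffusivity $\nu$ is the solution operator of $\beta$ at time $1$ and diffusivity $\theta\nu$. As $\theta\to0$, this converges strongly to the transport operator of $\beta$, uniformly for bounded $\nu$. We refer to this as \emph{running $\beta$ fast}.

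\subsection{Proof of Theorem \ref{thm:sharp}: double exponential decay of all data}
By rescaling time we may assume $t=1$. For $j=2,\dots,d$, let $A_j$ be the automorphism of $\TT^d$ that acts on $(x_1,x_j)$ by the symmetric matrix
\[
\begin{pmatrix}2&1\\1&1\end{pmatrix}=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}
\]
and fixes the other coordinates. Let $U_jf:=f\circ A_j^n$ and $H_\nu:=e^{\nu\Delta/(2d)}$. The operator
\[
T_\nu:=(U_d^{-1}H_\nu U_d)\cdots(U_2^{-1}H_\nu U_2)\,H_\nu
\]
is the Fourier multiplier with symbol $\exp\{-\frac{2\pi^2\nu}d(|k|^2+\sum_j|A_j^nk|^2)\}$.

If $k\ne0$, then $(k_1,k_j)\ne0$ for some $j\ge2$. Let $\kappa_\pm$ be the coordinates of $(k_1,k_j)$ in an orthonormal eigenbasis of the matrix above, corresponding to the eigenvalues $\gamma^{\pm1}$, where $\gamma=(3+\sqrt5)/2$. A direct computation gives $|\kappa_+\kappa_-|=|k_1^2-k_1k_j-k_j^2|/\sqrt5\ge1/\sqrt5$. Hence
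\[
|k|^2+|A_j^nk|^2\ge\kappa_-^2+\gamma^{2n}\kappa_+^2\ge2\gamma^n/\sqrt5 ,
\]
and the norm of $T_\nu$ on mean free functions is at most $\exp\{-2^n\nu/d\}$.

We now approximate $T_\nu$ by a solution operator. The operators $U_j^{\pm1}$ consist of $4n(d-1)$ compositions with shears $x_i\mapsto x_i\pm x_{i'}$ in total. Let $h_\eta$ be a smooth $1$-periodic function with $h_\eta(y)=y$ on $[\eta,1-\eta]$ and $\int_0^1|h_\eta'|\le2$. The field with $i$-th component $\pm h_\eta(x_{i'})$ and all other components zero is divergence free. We multiply it by a nonnegative smooth function of time with integral one, supported in $(0,1)$. The result has cost at most $2$, and its time one map agrees with the shear outside a set of measure $2\eta$. So the associated composition operators converge strongly as $\eta\to0$.

Define $b$ by running these fields fast, in the appropriate order and with the appropriate signs, and by setting $b=0$ for a time $1/(2d)$ at each factor $H_\nu$. This takes a total time $t'<1$, and we set $b=0$ afterwards. The field is smooth, and $M_1(1)\le8dn$.

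The claim is trivial for $\nu\le\mu':=d\,2^{-n}\log2$, so let $\nu\in[\mu',\mu]$. The first factor to act is $H_\nu$, and the set $\{H_\nu f:\norm f_{L^2}\le1,\ \nu\in[\mu',\mu]\}$ is precompact in $L^2$. So are its images under the successive partial products of $T_\nu$. Strong convergence of contractions is uniform on precompact sets. Hence, taking $\eta$ small and then running the shears fast enough, we ensure that $\norm{S^\nu_{t'}-T_\nu}\le\exp\{-2^n\mu/d\}$ for all $\nu\in[\mu',\mu]$. Thus $\norm{S_1^\nu}\le\norm{S^\nu_{t'}}\le2\exp\{-2^n\nu/d\}$. \qed

\subsection{Proof of Corollary \ref{cor:cost}}
Write $L:=\log(1/\mu)+\log\log(1/\eps)$, which is large if $\mu_0$ is small. For the upper bound, apply Theorem \ref{thm:sharp} on $(0,2\mu]$, with $t=1$ and the least $n$ such that $2^n\mu/d\ge\log(2/\eps)$. This $n$ is at most $CL$.

For the lower bound, let $b$ be a competitor and apply Theorem \ref{thm:operator} with $K=1$. The exceptional set has measure at most $2\mu/e<\mu$ in $(0,2\mu)$, so \eqref{eq:operator} holds at some $\nu\in[\mu,2\mu]$. With $A:=C(1+M_1(1))$, this gives
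\[
\log(1/\eps)\le A+2\mu\,e^A .
\]
So either $A\ge\frac12\log(1/\eps)\ge L/4$, where we used $\eps\le\mu$, or $A\ge L-\log4$. In both cases $M_1(1)\ge cL$. \qed

\subsection{Exceptional data at the endpoint}
Let $d=2$. For $1/h\in\mathbb N$, let $\Omega_h:=\{x\in\TT^2:0\le x_2\bmod h<h/2\}$. We use the following result of Bou-Rabee and Cooperman \cite[Proposition 1.3 with $J=n$, and Appendix A]{BRC}. There is a constant $C$ such that for every $n\in\mathbb N$ there is $h\le n^{-n}$ with this property: for every $\eta>0$, some smooth divergence free field, compactly supported in time in $(0,1)$ and of cost at most $Cn$, carries $\Omega_1$ to a set that differs from $\Omega_h$ in measure less than $\eta$.

\begin{proposition}\label{prop:counter}
Let $d=2$ and $u_0:=\mathbf 1_{\Omega_1}-\frac12\in BV\cap L^\infty$. For every $n\in\mathbb N$ there is a smooth admissible field with $M_1(1)\le Cn$ such that
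\[
\norm{u_1^\nu}_{L^2}\le2\exp\left\{-\nu\,n^{2n}\right\}\norm{u_0}_{L^2}\qquad\text{for every }\nu\in(0,1).
\]
In particular, Theorem \ref{thm:sobolev} fails for $p=1$.
\end{proposition}

\begin{proof}
Take the field above with $\eta$ small, and run it fast. We can arrange that at time $1/2$ the solution is within $e^{-n^{2n}}\norm{u_0}_{L^2}$ of $\mathbf 1_{\Omega_h}-\frac12$ in $L^2$, for all $\nu\in(0,1)$. Set $b=0$ afterwards. The function $\mathbf 1_{\Omega_h}-\frac12$ has the same norm as $u_0$, and all its frequencies satisfy $|k|\ge1/h\ge n^n$. So in time $1/2$ the heat flow reduces its norm by a factor $\exp\{-2\pi^2\nu n^{2n}\}$ or smaller. This proves the estimate.

A thin set cannot contain $[\frac14,\frac12]$, and $n^{2n}$ grows faster than any exponential of $n$. Hence \eqref{eq:sobolev} with $p=1$ cannot hold with a constant independent of $b$.
\end{proof}

\end{document}
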